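\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ab}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\U}{{\mathbf U}}
\newcommand{\V}{{\mathbf V}}
\newcommand{\W}{{\mathbf W}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Sm}{{\rm Sm}^+}
\newcommand{\Pol}{{\rm Pol}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Homc}{{\mathcal Hom}}
\newcommand{\Spec}{{\rm Spec}\,}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{examp}[theor]{Example}
\theoremstyle{definition}
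\newtheorem{defin}[theor]{Definition}

\title{Coherent sheaves as local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a theory of constructible sheaves on algebraic varieties in
characteristic zero in which coherent sheaves play the part of local systems. The
theory has the six operations for all morphisms, localization triangles, homotopy
invariance, Verdier duality, and finite-dimensional cohomology. The bounded derived
category of coherent sheaves on a smooth proper variety embeds into it fully
faithfully, and we prove that all local systems on such a variety are iterated
extensions of Tate twists of coherent complexes. Borel--Moore homology in weight zero
is computed by the polar complex. In particular, the polar de Rham theorem becomes a
case of Poincar\'e duality.
\end{abstract}

\section{Introduction}

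Coherent sheaves often behave like local systems in topology, and the simplest
instance of this is classical. Let $Y$ be a smooth projective curve, $D\subset Y$ a
finite set, and $F$ a vector bundle on $Y$. The exact sequences
$$
0\to F(-D)\to F\to F|_D\to 0\,,\qquad
0\to\omega_Y\otimes F\to\omega_Y(D)\otimes F\to F|_D\to 0
$$
give two long exact sequences of finite-dimensional spaces, which are exchanged by
Serre duality when $F$ is replaced by $F^\vee$. The first looks like the sequence for
cohomology of $Y\smallsetminus D$ with compact support, and the second looks like the
Gysin sequence.

Khesin and Rosly \cite{KR} developed this analogy into polar homology, whose chains are
subvarieties with logarithmic top forms and whose boundary map is the residue. Khesin,
Rosly, and Thomas \cite{KRT} for $F=\OO_Y$, and Gorchinskiy and Rosly \cite{GR} in
general, proved that
\begin{equation}\label{eq-GR}
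H_p(\Pol_\bullet(Y,F))\cong H^{d-p}(Y,\omega_Y\otimes F)
\end{equation}
for a smooth projective $Y$ of dimension $d$. In \cite{GR} this is compared with
Poincar\'e duality for a local system. In topology, Poincar\'e duality is a small part
of the formalism of six operations on constructible sheaves. Our aim is to show that
this whole formalism has a coherent counterpart.

To every variety $X$, possibly singular and non-proper, we attach a tensor triangulated
category $\D_c(X)$ of {\it constructible polar modules}. The main result
(Theorem~\ref{theor-main}) says that these categories carry the operations $f^*$,
$f_*$, $f_!$, $f^!$, $\otimes$, $\Homc$ with the usual properties, including
localization and Verdier duality, and that all spaces of morphisms are
finite-dimensional. For a smooth proper $Y$, there is a tensor functor
$L\colon D^b(Y)\to\D_c(Y)$ from the bounded derived category of coherent sheaves with
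\begin{equation}\label{eq-main}
\Hom(LE,LF(q)[m])\cong\Ext^{m-q}_Y(E,F\otimes\Omega^q_Y)\,,
\end{equation}
where $(q)$ is the Tate twist. Moreover, the local systems on $Y$, that is, the
dualizable objects in $\D_c(Y)$, are {\it exactly} the iterated extensions of the
objects $LE(n)$. Equivalently, they are the complexes of graded Higgs sheaves. Thus we
obtain a theory of coefficients for Hodge cohomology in which no stability or
polarization condition is imposed.

Let us compare this with earlier theories. Deligne \cite{De} defined $f_!$ for coherent
sheaves by passing to pro-objects, and Clausen and Scholze \cite{CS} obtained six
operations by passing to solid modules. For recent formalisms without homotopy
invariance, see \cite{Ki,NA}. These approaches retain the usual coherent or Hodge
cohomology, which is infinite-dimensional already for the affine line. Finiteness and
localization hold for mixed Hodge modules \cite{Sa} and mixed twistor modules
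\cite{Mo}. However, the Higgs bundles that occur there on a projective variety are
semistable with vanishing Chern classes \cite{Si}, so that $\OO_{\P^1}(1)$ is excluded.
Algebraic formulas for direct images of such Higgs bundles in semistable families of
curves are given in \cite{DPS}. Finally, modules over a motivic ring spectrum have six
operations \cite{CD,Dr}, and logarithmic Hodge cohomology is representable in motivic
categories \cite{BPO}, but the usual constructible objects in this setting are of
geometric origin.

The idea of the construction is the following. A vector bundle on $Y$ is locally
trivial in the Zariski topology, but a trivialization on an open subset $U$ does not
respect the orders of poles along $Y\smallsetminus U$. So we use a topology in which one
can also localize at infinity. Its objects are morphisms $U\to P$ taken up to proper
modifications of $P$, that is, discretely ringed adic spaces in the sense of Huber and
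Temkin \cite{Te}. Logarithmic forms on such spaces were studied by H\"ubner \cite{Hu},
and they were used for tame cohomology in \cite{Ko,Me}. We show that the localization
theorem of Morel and Voevodsky \cite{MV} remains true for this topology (see \cite{Ma}
for other settings). Hence the theory of Ayoub \cite{Ay} and Cisinski--D\'eglise
\cite{CD} applies to modules over the algebra of logarithmic forms. The classification
of local systems needs a further argument. We show that the vanishing of a local system
in low weights is inherited by its restrictions to smooth subvarieties, and we apply
this to the diagonal in $Y\times Y$. The proof uses cyclic covers and semistable
reduction, and it is modelled on the Kashiwara--Malgrange filtration.

Section~\ref{sect-log} introduces the topology and computes the cohomology of
logarithmic forms in it. Section~\ref{sect-main} contains the definitions and the main
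theorem, which is proved in Section~\ref{sect-proof}. In Section~\ref{sect-further} we
recover the polar complex and~\eqref{eq-GR}, explain the relation with Higgs sheaves,
and indicate the limits of the analogy.

\section{Logarithmic forms on pairs}\label{sect-log}

We work over an algebraically closed field $k$ of {\it characteristic zero}. A variety
is a separated $k$-scheme of finite type. Derived categories are regarded as stable
$\infty$-categories \cite{Lu}, and pull-backs and tensor products of complexes are
derived.

\begin{defin}
A {\it pair} $\U=(U,P)$ is a morphism of varieties $\pi\colon U\to P$. A morphism
$g\colon U\to Q$ is {\it bounded} on $\U$ if the closure of the image of
$(\pi,g)\colon U\to P\times Q$ is proper over $P$. A {\it morphism of pairs} $\U'\to\U$
is a morphism $f\colon U'\to U$ such that $\pi f$ is bounded on $\U'$.
\end{defin}

Pairs form a category with fibre products $(U_1\times_UU_2,P_1\times P_2)$. We identify
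a variety $U$ with the pair $(U,\Spec k)$. We call $(U,P')$ a {\it presentation} of
$(U,P)$ if the identity of $U$ is an isomorphism between these pairs. This is so when
$\pi$ factors through a proper morphism $P'\to P$. In particular, $(U,P)\cong U$ for a
proper $P$, and by Nagata's theorem every pair has a presentation with $U$ open in $P$.
The theorem of Raynaud and Gruson \cite[5.7.12]{RG}, applied to the closure of a graph,
gives the following.
\begin{itemize}
\item[(RG)]
If $U$ is open in $P$, then every bounded morphism $U\to Q$ extends to a blow-up of $P$
whose center does not meet $U$.
\end{itemize}

An {\it N-covering} of $(U,P)$ is a family $(U_a,P)$, where $\{U_a\to U\}$ is a finite
Nisnevich covering. A {\it Z-covering} is a family $(\pi^{-1}(P_a),P_a)$, where
$\{P_a\}$ is a finite open covering of $P$ in any presentation. By (RG), both classes
are stable under base change. Unless stated otherwise, we use the topology that they
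generate. A presheaf of complexes is a sheaf for this topology if and only if it
satisfies descent for both classes \cite[Cor.~C.2]{Ho}.

\begin{lemma}\label{lemma-Z}
A composition of Z-coverings is refined by a Z-covering. So is any family $(U_a,P)$
given by a finite open covering of $U$.
\end{lemma}
\begin{proof}
We may assume that $U$ is open in $P$. By (RG), a Z-covering of $(U\cap P_a,P_a)$ is
refined by an open covering of a blow-up of $P_a$ with center outside $U$. Blowing up
the closures of all these centers in $P$ proves the first assertion. For the second
one, let $C_a$ be the closure of $U\smallsetminus U_a$ in $P$ and blow up the
scheme-theoretic intersection of the $C_a$. Their strict transforms have no common
point, so the complements form the required covering.
\end{proof}

Suppose that $U$ is smooth. A {\it model} of $\U$ is a presentation $(U,\bar U)$ in
which $\bar U$ is smooth and $U$ is the complement of a simple normal crossing divisor
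$D$. By Hironaka's theorem, models exist, any two are dominated by a third, and every
morphism of pairs extends to suitable models. For a morphism $b\colon\bar U'\to\bar U$
between models of the same pair, one has
\begin{equation}\label{eq-EV}
Rb_*\Omega^q_{\bar U'}(\log D')\cong\Omega^q_{\bar U}(\log D)\,,
\end{equation}
see \cite{EV1} and \cite[Theorem~31.1]{MP}. Hence the formula
$\Omega^q_+(\U):=H^0(\bar U,\Omega^q_{\bar U}(\log D))$ defines a presheaf on the
category of pairs with smooth $U$ (cf.\ \cite{Hu}).

\begin{prop}\label{prop-log}
The presheaf $\Omega^q_+$ is a sheaf, and the following is true:
\begin{itemize}
\item[(i)]
For any model, $R\Gamma(\U,\Omega^q_+)\cong R\Gamma(\bar U,\Omega^q_{\bar U}(\log D))$.
The same holds for any presentation in which $U\subset\bar U$ is a toroidal embedding.
\item[(ii)]
One has $R\Gamma(\U\times\Ab^1,\Omega^q_+)\cong R\Gamma(\U,\Omega^q_+)$ and
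$$
R\Gamma(\U\times\Gm,\Omega^q_+)\cong R\Gamma(\U,\Omega^q_+)\oplus
R\Gamma(\U,\Omega^{q-1}_+)\cdot d\log t\,.
$$
\item[(iii)]
If $U'\to U$ is an \'etale Galois covering with group $G$, then
$R\Gamma((U,P),\Omega^q_+)\cong R\Gamma((U',P),\Omega^q_+)^G$.
\end{itemize}
\end{prop}
\begin{proof}
Consider first only Z-coverings. By Lemma~\ref{lemma-Z} and (RG), the affine open
coverings of models $\bar U'\to\bar U$ are cofinal in the resulting topology.
By~\eqref{eq-EV}, their \v Cech complexes compute
$R\Gamma(\bar U,\Omega^q_{\bar U}(\log D))$. So $\Omega^q_+$ is a Z-sheaf, and by
Cartan's criterion it is acyclic on pairs that have an affine model. Hence its
Z-cohomology is given by the formula in $(i)$.

We now check descent for N-coverings. Fix $P$, let $h^q(U)$ be the Z-cohomology complex
of $\Omega^q_+$ on $(U,P)$, and let $h^q_S(U)$ be the fibre of
$h^q(U)\to h^q(U\smallsetminus S)$ for a closed subset $S$. By the excision criterion
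\cite[\S3.1]{MV}, we need to show that $h^q_S(U)\cong h^q_S(U')$ when $U'\to U$ is
\'etale and is an isomorphism over the reduced subscheme $S$. The triangles
$$
h^q_{S'}(U)\to h^q_S(U)\to h^q_{S\smallsetminus S'}(U\smallsetminus S')
$$
and Noetherian induction reduce this to a smooth $S$. By Lemma~\ref{lemma-Z}, the
question is Zariski local on $U$. So we may assume that $S$ is the zero fibre of a
smooth morphism $U\to\Ab^c$.

Let $i\colon H\to U$ be a smooth divisor with open complement $j$. On pairs smooth over
$U$, the sequence of Z-sheaves
$$
0\to\Omega^q_+\to j_*\Omega^q_+\xrightarrow{\rm res}i_*\Omega^{q-1}_+\to 0
$$
is exact, and the higher direct images under $i$ and $j$ vanish. Both facts are seen on
affine models in which the closure of $H$ is smooth and transversal to the boundary.
Thus $h^q_S(U)\cong h^{q-1}_S(H)[-1]$ for $S\subset H$, compatibly with \'etale
pull-backs. Repeating this $c$ times, we identify both $h^q_S(U)$ and $h^q_S(U')$ with
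$h^{q-c}(S)[-c]$. This proves the sheaf property and $(i)$ for models.

The toroidal case follows, because a toroidal resolution $b$ satisfies $Rb_*\OO=\OO$
and $b^*\Omega^q(\log)=\Omega^q(\log)$, see \cite{KKMS,Ka}. For $(ii)$, use the model
$\bar U\times\P^1$ and the K\"unneth formula. For $(iii)$, let
$\nu\colon\bar U'\to\bar U$ be the normalization of a model in $U'$. By Abhyankar's
lemma, $\bar U'$ is toroidal and $\nu^*\Omega^q(\log)=\Omega^q(\log)$. It remains to use
$(i)$ and the equality $(\nu_*\OO)^G=\OO$.
\end{proof}

\section{Statement of the main result}\label{sect-main}

\subsection{Polar modules}

For a variety $X$, let $\Sm_X$ be the category of pairs $(U,P)$ together with a smooth
morphism $U\to X$. Morphisms are required to commute with the maps to $X$. No map
$P\to X$ is given. A morphism $f\colon X'\to X$ induces the base change functor
$(U,P)\mapsto(U\times_XX',P)$.

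Let $\Sc(X)$ be the category of sheaves on $\Sm_X$ with values in the derived category
of $\Z$-graded $k$-vector spaces. We call the additional grading the {\it weight},
write $M_q$ for the component of weight $q$, and put $M(n)_q:=M_{q+n}$. The exterior
product makes
$$
\Hc:=\bigoplus_{q\geqslant 0}\Omega^q_+[-q]\,,
$$
with $\Omega^q_+$ in weight $q$ and with zero differential, a commutative algebra in
$\Sc(\Spec k)$. Let $\Hc_X$ be its inverse image in $\Sc(X)$. For a smooth $X$, this is
the restriction of $\Hc$ to $\Sm_X$.

\begin{defin}\label{defin-module}
A {\it polar module} on $X$ is an $\Hc_X$-module $M$ in $\Sc(X)$ such that, for all
$\U$ in $\Sm_X$, the maps
$$
M(\U)\to M(\U\times\Ab^1)\,,\qquad
(1,d\log t)\colon M(\U)\oplus M(\U)(-1)[-1]\to M(\U\times\Gm)
$$
are isomorphisms. We denote the category of polar modules by $\D(X)$.
\end{defin}

These conditions say that $\Homc(C,M)=0$ for two $\Hc_X$-modules $C$ pulled back from
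the point. So $\D(X)$ is the quotient of the category of $\Hc_X$-modules by the
localizing tensor ideal that they generate. In particular, $\D(X)$ is a closed tensor
category, and there are adjoint functors $f^*$, $f_*$, where
$(f_*M)(\U)=M(\U\times_XX')$. If $X$ is smooth, the unit object $\one$ is $\Hc_X$
itself, by Proposition~\ref{prop-log}$(ii)$.

Let $Y$ be a smooth proper variety and $g\colon T\to Y$ a morphism from a smooth
variety. To an open subset $W\subset Y$ we assign the pair
$\lambda_g(W):=(g^{-1}(W),W)$ in $\Sm_T$. This functor preserves coverings and
intersections. It also preserves the final object, because $Y$ is proper. Hence it
induces a tensor functor $\lambda_g^*$ on sheaves. Functions on $W$ give sections of
$\Omega^0_+$ on $\lambda_g(W)$, so for a complex of $\OO_Y$-modules $E$ we can put
$$
L_gE:=\Hc_T\otimes_{\lambda_g^*\OO_Y}\lambda_g^*E\,.
$$
If $E$ is in $D^b(Y)$, then $E$ is perfect and $L_gE$ is a dualizable $\Hc_T$-module.
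Then $L_gE=\Homc(L_gE^\vee,\Hc_T)$ is a polar module. For $g={\rm id}$ we get a tensor
functor
$$
L\colon D^b(Y)\to\D(Y)\,.
$$
The base change of $\lambda_{\rm id}(W)$ to $T$ is $\lambda_g(W)$, so that $L_g=g^*L$.
If $T$ is proper too, then $\lambda_g(W)\cong\lambda_{\rm id}(g^{-1}(W))$, whence
$g^*L\cong Lg^*$.

\begin{defin}\label{defin-constr}
The category $\D_c(X)$ of {\it constructible} polar modules is the thick subcategory of
$\D(X)$ generated by the objects
\begin{equation}\label{eq-gen}
f_*\,g^*LE(n)\,,\qquad X\xleftarrow{\ f\ }T\xrightarrow{\ g\ }Y\,,
\end{equation}
where $T$ is smooth, $f$ is proper, $Y$ is smooth and proper, $E\in D^b(Y)$, and
$n\in\Z$. A {\it local system} on $X$ is a constructible polar module that is
dualizable with respect to the tensor product.
\end{defin}

\begin{theor}\label{theor-main}
\hspace{0cm}
\begin{itemize}
\item[(i)]
The categories $\D_c(X)$ carry adjoint pairs of functors $(f^*,f_*)$ and $(f_!,f^!)$
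for all morphisms of varieties $f$, and $(\otimes,\Homc)$. They have the following
properties:
\begin{itemize}
\item[(a)] $f_!$ satisfies base change and the projection formula, and $f_!=f_*$ for a
proper $f$;
\item[(b)] $f^!\cong f^*(d)[2d]$ for $f$ smooth of relative dimension $d$;
\item[(c)] a closed embedding $i$ with open complement $j$ gives an exact triangle
$j_!j^*M\to M\to i_*i^*M$, and $i_*$ is fully faithful;
\item[(d)] $M\cong f_*f^*M$ for the projection $f\colon X\times\Ab^1\to X$;
\item[(e)] the functor $\DD:=\Homc(-,K_X)$, where $K_X:=(X\to\Spec k)^!\one$, satisfies
$\DD^2\cong{\rm id}$ and exchanges $f_*$ with $f_!$ and $f^*$ with $f^!$.
\end{itemize}
\item[(ii)]
The category $\D_c(\Spec k)$ is the bounded derived category of finite-dimensional
graded vector spaces. For all $X$ and $M,N\in\D_c(X)$, the space
$\bigoplus_{q,m}\Hom(M,N(q)[m])$ is finite-dimensional.
\item[(iii)]
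For a smooth proper $Y$, the isomorphism~\eqref{eq-main} holds. In particular, the
tensor functor $L\colon D^b(Y)\to\D_c(Y)$ is fully faithful.
\item[(iv)]
Every object of $\D_c(X)$ restricts to local systems on the strata of some finite
stratification of $X$. The thick category $\D_c(X)$ is generated by the objects
$f_!\,g^*LE(n)$ with $f$ quasi-finite.
\item[(v)]
For a smooth proper $Y$, the local systems on $Y$ are exactly the finite iterated
extensions of the objects $LE(n)$, where $E\in D^b(Y)$ and $n\in\Z$.
\end{itemize}
\end{theor}

By $(iii)$, there are no morphisms from $LE(a)$ to $LF(b)$ for $b<a$. So $(v)$ gives a
semiorthogonal decomposition of the category of local systems into copies of $D^b(Y)$
indexed by $\Z$.

\subsection{The dictionary with topology}

Theorem~\ref{theor-main} continues the dictionary of \cite{KR,GR} as follows:
$$
\begin{array}{rcl}
\mbox{constant sheaf}&\longleftrightarrow&\mbox{algebra of logarithmic forms}\\
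\mbox{local system}&\longleftrightarrow&\mbox{coherent sheaf, graded Higgs sheaf}\\
\mbox{constructible complex}&\longleftrightarrow&\mbox{constructible polar module}\\
\mbox{direct image from an open set}&\longleftrightarrow&\mbox{logarithmic poles}\\
\mbox{extension by zero}&\longleftrightarrow&\mbox{vanishing on the boundary}\\
\mbox{Verdier duality}&\longleftrightarrow&\mbox{Serre duality}\\
\mbox{Borel--Moore chains}&\longleftrightarrow&\mbox{polar chains}
\end{array}
$$

\begin{examp}
Let $Y$, $D$, and $F$ be as in the first paragraph of the introduction, with embeddings
$i\colon D\to Y$ and $j\colon Y\smallsetminus D\to Y$. The first exact sequence there
is the weight zero part of the triangle $j_!j^*LF\to LF\to i_*i^*LF$. The second one is
the weight one part of the triangle $i_*i^!LF\to LF\to j_*j^*LF$.
\end{examp}

\section{Proof of the main result}\label{sect-proof}

\subsection{Localization}

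Let $\Ac(X)\subset\Sc(X)$ be the category of $\Ab^1$-invariant sheaves. It is a tensor
localization of the category of presheaves, and we call a morphism of presheaves an
{\it equivalence} if it becomes invertible in $\Ac(X)$. The category $\Ac(X)$ is
generated under colimits, shifts, and twists by the linearized representable presheaves
$k[\U]$. For a smooth $f$, the functor $f^*$ has a left adjoint $f_\#$ induced by
composition with $f$. It satisfies base change and the projection formula, as one sees
on these generators.

\begin{prop}\label{prop-loc}
Let $i\colon Z\to X$ be a closed embedding with open complement $j$. The functor
$i_*\colon\Ac(Z)\to\Ac(X)$ preserves colimits, is fully faithful, and satisfies the
projection formula. The triangle $j_\#j^*\to{\rm id}\to i_*i^*$ is exact.
\end{prop}
\begin{proof}
We follow the plan of \cite[Theorem~3.2.21]{MV}. The additional points concern
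Z-coverings and boundedness. Write $\U_Z$ for the base change of $\U$ to $Z$, and let
$O$ be the presheaf of sets represented by $X\smallsetminus Z$.

{\it Step 1.} We show that $i_*$ preserves equivalences between presheaves that vanish
on the empty pair. Let $F$ be a presheaf of sets on $\Sm_Z$ whose value on the empty
pair is a point, and let $\bar k[F]$ be its linearization with this value changed to
zero. Then
$$
i_*\bar k[F]=k[i_*F]/k[O]\,.
$$
On presheaves, $i_*$ preserves colimits. So it is enough to treat the generating
equivalences $\bar k[\V\times\Ab^1]\to\bar k[\V]$ and $\bar k[R]\to\bar k[\V]$, where
$R$ is the sieve generated by an N-covering or a Z-covering and by the empty pair. In
the first case, $i_*(\V\times\Ab^1)=i_*\V\times i_*\Ab^1$, and the multiplication
$\Ab^1\times i_*\Ab^1\to i_*\Ab^1$ contracts the second factor.

In the second case, we have to show that the inclusion $i_*R\subset i_*\V$ is locally
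surjective. Thus, given a covering of $\U_Z$, we need a covering of $\U$ whose
non-empty restrictions to $Z$ refine it. For N-coverings this exists because a non-zero
quotient of a henselian local ring is henselian. For a Z-covering, let $U$ be open in
$P$ and let $P_Z\subset P$ be the scheme-theoretic closure of $U_Z$. By (RG), we may
assume that the covering comes from an open covering of the blow-up of $P_Z$ at a
center $C$ disjoint from $U_Z$. Then $C$ is disjoint from $U$, and this blow-up is a
closed subscheme of the blow-up of $P$ at $C$. It remains to extend the open subsets
and to add the complement of this closed subscheme.

Since $i_*$ also preserves $\Ab^1$-invariant sheaves, it commutes with the localization
functors. Hence $i_*\colon\Ac(Z)\to\Ac(X)$ preserves colimits, and $i_*i^*k[\U]$ is
represented by $k[i_*\U_Z]/k[O]$.

{\it Step 2.} It suffices to check the exactness of the triangle on $k[\U]$. By Step~1,
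we have to show that the map of presheaves of sets
$$
G:=\U\sqcup_{\U\times O}O\to i_*\U_Z
$$
becomes an equivalence after linearization. The target is a homotopy colimit of
representable presheaves, and such colimits commute with base change. So it is enough
to consider the base change $\Phi\to\V$ of this map along a morphism $\V\to i_*\U_Z$,
that is, along some $\tau\colon\V_Z\to\U_Z$.

For a pair $\W$ over $\V$, the set $\Phi(\W)$ is a point if $W_Z$ is empty. Otherwise it
is the set of morphisms $\W\to\U$ over $X$ that agree with $\tau$ on $W_Z$. Define
$\Phi'\supset\Phi$ in the same way, but using all morphisms of varieties
$a\colon W\to U$ over $X$, with no boundedness condition.

We claim that $\Phi\to\Phi'$ is locally surjective. Let $\U=(U,P)$ and choose a
compactification $P\subset\bar P$. Given $a$, choose a presentation $\W=(W,Q)$ such that
$W$ is open in $Q$ and $\pi a$ extends to $\bar a\colon Q\to\bar P$. The morphism
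$\pi a$ is bounded on $\W_Z$, because $a$ agrees with $\tau$ there. This means that
$\bar a$ maps the closure $Q_Z$ of $W_Z$ into $P$. So $\bar a^{-1}(P)$ and
$Q\smallsetminus Q_Z$ define a Z-covering of $\W$. On the first member $\pi a$ is
bounded, and the second member has empty base change to $Z$. This proves the claim.

The presheaf $\Phi'$ is the one treated in \cite{MV}. Zariski locally on $V$, there is
an \'etale morphism from a neighborhood of the graph of $\tau$ in $U\times_XV$ to
$\Ab^n_V$ that takes this graph into the zero section. By Hensel's lemma, it identifies
$\Phi'$, locally for N-coverings, with the presheaf of maps to $\Ab^n$ that vanish over
$Z$. The latter is contracted by homotheties.

{\it Step 3.} Suppose that $i_*N=0$, and let $(V,P)$ be in $\Sm_Z$. If $P$ is affine, we
may replace it by an affine space. Each point of $V$ has a neighborhood $V'=U_Z$ with
$U$ affine and smooth over $X$, and the morphism $V'\to P$ extends to $U$. So $N$
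vanishes on $(V'',P)$ for all open $V''\subset V'$. By descent, $N(V,P)=0$, first for
affine $P$ and then for all $P$. Thus $i_*$ is conservative.

Since $j^*i_*=0$, Step~2 gives $i_*\cong i_*i^*i_*$, whence $i^*i_*\cong{\rm id}$. The
projection formula is checked after applying $i^*$ and $j^*$, which are jointly
conservative by Step~2.
\end{proof}

\begin{corol}\label{corol-six}
The categories $\D(X)$ carry six operations with the properties (a)--(d) of
Theorem~\ref{theor-main}$(i)$.
\end{corol}
\begin{proof}
By the description following Definition~\ref{defin-module} and by
\cite[Theorem~4.8.4.6]{Lu}, we have
$$
\D(X)=\Ac(X)\otimes_{\Ac(\Spec k)}\D(\Spec k)\,,
$$
where the tensor product is that of presentable categories. The functors $f^*$, $f_\#$,
$i_*$ on $\Ac$ preserve colimits, and by the projection formulas the adjunctions
$(f_\#,f^*)$ and $(i^*,i_*)$ are linear over $\Ac(\Spec k)$. So these adjunctions, the
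formulas for $f_\#$, and Proposition~\ref{prop-loc} pass to $\D$.

Homotopy invariance holds by definition. Also by definition, the reduced object of
$\Gm$ is $\one(1)[1]$, so that the reduced object of $\P^1$ is the invertible object
$\one(1)[2]$. The conditions defining polar modules, including descent, are expressed
by finite diagrams. Hence colimits in $\D(X)$ are computed objectwise, and every $f_*$
preserves colimits and has a right adjoint.

These are the axioms of a motivic category \cite[Def.~2.4.45]{CD}. The hyperplane
classes in
$$
H^1(\P^n,\Omega^1)=\Hom_{\D(\P^n)}(\one,\one(1)[2])
$$
are compatible, and on $\P^1$ they give the class of $d\log t$. So they define an
orientation \cite[2.4.38--2.4.40]{CD}. By the theorem of Ayoub \cite{Ay}, in the form
\cite[Theorem~2.4.50]{CD}, every oriented motivic category has six operations with the
properties (a)--(d).
\end{proof}

\subsection{Underlying coherent complexes}

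Let $T$ be smooth, $M\in\D(T)$, and let $\bar U$ be a model of a pair in $\Sm_T$. The
rule $W\mapsto M(W\cap U,W)$ for open $W\subset\bar U$ defines a graded complex of
$\OO_{\bar U}$-modules, which we denote by $M\langle\bar U\rangle$. It is a module over
$$
\Lambda_{\bar U}:=\one\langle\bar U\rangle=\bigoplus_q\Omega^q_{\bar U}(\log D)[-q]\,.
$$
For the pair $(T,T)$ we write $\rho(M):=M\langle T\rangle$. If $T=Y$ is proper, then by
construction
\begin{equation}\label{eq-adj}
\Hom(LE,M)=\Hom_{\OO_Y}(E,\rho(M)_0)\,.
\end{equation}

\begin{lemma}\label{lemma-rho}
Let $T$ be smooth and $M\in\D(T)$.
\begin{itemize}
\item[(i)]
Let $g\colon T\to Y$ be a morphism to a smooth proper variety, and suppose that
$U\to Y$ extends to $\bar g\colon\bar U\to Y$. Then
$(M\otimes g^*LE)\langle\bar U\rangle\cong M\langle\bar U\rangle\otimes\bar g^*E$ for
$E\in D^b(Y)$.
\item[(ii)]
For a proper morphism $f$ from $T$ to a smooth variety, $\rho(f_*M)\cong Rf_*\rho(M)$.
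\item[(iii)]
For an \'etale Galois covering $p\colon T'\to T$ with group $G$, one has
$M\cong(p_*p^*M)^G$.
\end{itemize}
\end{lemma}
\begin{proof}
The tensor product of $\Hc_T$-modules $M\otimes L_gE=\Homc(L_gE^\vee,M)$ is already a
polar module. For this tensor product, the natural map from right to left in $(i)$ is
defined for all complexes of $\OO_Y$-modules $E$. Over $\bar g^{-1}(W)$ it depends only
on $E|_W$, and it is an isomorphism for $E=\OO_Y$. Hence it is an isomorphism for every
perfect $E$.

Part $(ii)$ holds because $(f^{-1}(W),W)\cong(f^{-1}(W),f^{-1}(W))$. Part $(iii)$ for
$M=\one$ is Proposition~\ref{prop-log}$(iii)$, and the general case follows from the
projection formula.
\end{proof}

\begin{lemma}\label{lemma-gen}
Let $Z\subset X$ be a closed subset. The category $\D_c(X)$ contains $f_!\,g^*LE(n)$ for
every variety $T$ and all morphisms $f\colon T\to X$, $g\colon T\to Y$ with $Y$ smooth
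and proper. It is generated by those objects~\eqref{eq-gen} for which $T$ is connected
and the set $f^{-1}(Z)$ is either $T$ or a simple normal crossing divisor, possibly
empty.
\end{lemma}
\begin{proof}
We show by induction on $\dim T$ that $f_!\,g^*LE(n)$ lies in the thick subcategory
generated by these special objects. By the localization triangle and the induction
hypothesis, this assertion does not change when $T$ is replaced by a dense open subset
of $T_{red}$. So we may assume that $T$ is smooth and connected and maps either into $Z$
or into $X\smallsetminus Z$. By the theorems of Nagata and Hironaka, $T$ is dense and
open in a smooth variety $T'$ which is proper over $X\times Y$ and in which the preimage
of $Z$ has the required shape. The assertion holds for $T'$, and hence for $T$.
\end{proof}

\begin{lemma}\label{lemma-Kunneth}
Let $V$, $V'$ be smooth, $M\in\D_c(V)$, and $M'\in\D_c(V')$. Then each $\rho(M)_q$ is in
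$D^b(V)$, only finitely many of these complexes are non-zero, and the natural map
$\rho(M)\boxtimes\rho(M')\to\rho(M\boxtimes M')$ is an isomorphism.
\end{lemma}
\begin{proof}
It is enough to consider generators. By Lemma~\ref{lemma-rho},
$$
\rho(f_*g^*LE)_q=Rf_*(g^*E\otimes\Omega^q_T)[-q]\,.
$$
By base change and the projection formula, the exterior product of two generators is
$(f\times f')_*(g\times g')^*L(E\boxtimes E')$, up to a twist. So the lemma follows from
the finiteness theorem and the K\"unneth formula for coherent sheaves.
\end{proof}

\subsection{Duality and finiteness}

\begin{proof}[Proof of Theorem~\ref{theor-main}$(i)$--$(iii)$]
We argue as for constructible motives \cite{Ay}. By Lemma~\ref{lemma-gen}, base change,
and the projection formula, the functors $f_!$, $f^*$, $\otimes$ preserve
constructibility. The formulas $\DD f_!\cong f_*\DD$ and $\DD f^*\cong f^!\DD$ hold on
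$\D$ by adjunction from the projection formula.

Consider a generator $f_*N$ as in~\eqref{eq-gen}, with $T$ connected of dimension $d$.
The object $N$ is dualizable and $K_T=\one(d)[2d]$ is invertible. So $N\cong\DD^2N$, and
$\DD f_*N=f_*N^\vee(d)[2d]$ is constructible. For any $A\in\D(X)$, the biduality map of
$f_*N$ induces the composition of the bijections
$$
\Hom(A,f_*N)\cong\Hom(f^*A\otimes\DD N,K_T)\cong\Hom(A\otimes f_*\DD N,K_X)\cong
\Hom(A,\DD^2f_*N)\,.
$$
Therefore $\DD$ preserves $\D_c(X)$ and is an involution there. On constructible objects
we now have
$$
f_*\cong\DD f_!\DD\,,\qquad f^!\cong\DD f^*\DD\,,\qquad
\Homc(M,N)\cong\DD(M\otimes\DD N)\,.
$$
So these functors preserve constructibility too. With Corollary~\ref{corol-six}, this
proves $(i)$.

The category $\D_c(\Spec k)$ is generated by the twists of the objects $f_*LE$, where
$f\colon T\to\Spec k$ is smooth and proper and $E\in D^b(T)$. Applying
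Lemma~\ref{lemma-rho}$(i)$ to the models $\bar U\times T$ and using the K\"unneth
formula, we see that the natural map
$$
R\Gamma(T,E\otimes\Lambda_T)\otimes_k\Hc\to f_*LE
$$
is an isomorphism. So $f_*LE$ is a finite sum of objects $\one(n)[m]$. Since
$\Hc(\Spec k)=k$, the first assertion in $(ii)$ follows. The second one is obtained by
applying the first to the direct image of $\Homc(M,N)$ on the point.

Finally, $(iii)$ follows from~\eqref{eq-adj} and the equality
$\rho(LF)_q=F\otimes\Omega^q_Y[-q]$.
\end{proof}

\subsection{The generic structure of direct images}\label{subsect-generic}

Let $B$ be a smooth projective variety and $U\subset B$ the complement of a simple
normal crossing divisor. The functor $M\mapsto M\langle B\rangle$ from $\Hc_U$-modules
to graded $\Lambda_B$-modules has the left adjoint
$$
\widetilde LA:=\Hc_U\otimes_{\lambda^*\Lambda_B}\lambda^*A\,,\qquad
\lambda(W):=(W\cap U,W)\,,
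$$
and $\widetilde L(\Lambda_B\otimes E)=(LE)|_U$. Recall from \cite{AK} that a morphism
$\varphi\colon S\to B$ of projective varieties is {\it weakly semistable} if it is flat,
has reduced fibres, and is toroidal with respect to $\varphi^{-1}(U)\subset S$ and
$U\subset B$. Such a morphism is log smooth and saturated.

\begin{lemma}\label{lemma-semistable}
Let $\varphi\colon S\to B$ be weakly semistable, $g\colon S\to Y$ a morphism to a smooth
proper variety, and $E\in D^b(Y)$. Then $N:=(\varphi_*g^*LE)|_U$ is an iterated
extension of the objects $(LE_q)|_U(-q)[-q]$, where
$$
E_q:=R\varphi_*(g^*E\otimes\Omega^q_{S/B}(\log))\,.
$$
\end{lemma}
\begin{proof}
Let $\Lambda_S$ be the algebra of logarithmic forms on $S$. By
Lemma~\ref{lemma-rho}$(i)$, applied to a toroidal resolution of $S$, we have
$N\langle B\rangle=R\varphi_*(g^*E\otimes\Lambda_S)$. Filter $\Lambda_S$ by the
$\varphi^*\Lambda_B$-submodules generated in weights at most $q$. The graded pieces are
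$\varphi^*\Lambda_B\otimes\Omega^q_{S/B}(\log)(-q)[-q]$. So $N\langle B\rangle$ has a
finite filtration with pieces $\Lambda_B\otimes E_q(-q)[-q]$. It remains to show that
the counit $\widetilde L(N\langle B\rangle)\to N$ is an isomorphism.

Take a pair in $\Sm_U$ and a model $\bar W$ of it with a morphism $c\colon\bar W\to B$.
The base change $\varphi'\colon S'=S\times_B\bar W\to\bar W$ is again log smooth and
saturated. So $S'$ is toroidal, and $N\langle\bar W\rangle$ has a filtration of the same
kind, with coherent complexes $E'_q$ on $\bar W$. By Lemma~\ref{lemma-rho}$(i)$, the
counit on $\bar W$ is the map
$$
\Lambda_{\bar W}\otimes_{c^{-1}\Lambda_B}c^{-1}N\langle B\rangle\to
N\langle\bar W\rangle
$$
given by pull-back of forms. It respects the filtrations, and on graded pieces it is
induced by the base change maps $c^*E_q\to E'_q$. These are isomorphisms because
$\varphi$ is flat.
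\end{proof}

\begin{proof}[Proof of Theorem~\ref{theor-main}$(iv)$]
If $f$ is smooth and proper of relative dimension $d$ and $N$ is dualizable, then
$$
\Homc(f_*N,M)\cong f_*(N^\vee\otimes f^*M)(d)[2d]\cong\Homc(f_*N,\one)\otimes M\,,
$$
so that $f_*N$ is dualizable. By generic smoothness, each generator~\eqref{eq-gen} is
therefore dualizable on a dense open subset of $X_{red}$. The same then holds for all
constructible objects, and the first assertion follows by Noetherian induction.

Let $\mathcal Q$ be the thick subcategory generated by the objects with $f$
quasi-finite. We show by induction on $\dim T$ that $[T]:=f_!\,g^*LE$ is in
$\mathcal Q$ for all $f$. As in Lemma~\ref{lemma-gen}, we may assume that $T$ is
integral, and the assertion depends only on the birational class of $T$ over
$X\times Y$. By Lemma~\ref{lemma-rho}$(iii)$, applied to a Galois closure, $[T]$ is a
direct summand of $[T']$ for any finite \'etale covering $T'$ of a smooth $T$. So we may
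also pass to finite extensions of $k(T)$.

Let $K$ be the algebraic closure in $k(T)$ of the function field of $\overline{f(T)}$.
The generic fibre of $T$ over $K$ is geometrically integral. By the theorem of
Abramovich and Karu \cite[Theorem~0.3]{AK}, a surjective morphism of projective
varieties with such a generic fibre becomes weakly semistable after an alteration of the
base and a modification of the total space. Hence we may assume that
$T=\varphi^{-1}(U')$, where $\varphi\colon S\to B$ and $g\colon S\to Y$ are as in
Lemma~\ref{lemma-semistable}, $U'\subset U$ is open, and $f$ factors through a
quasi-finite morphism $U'\to X$. That lemma now shows that $[T]$ is in $\mathcal Q$.
\end{proof}

\subsection{Cyclic covers}

Let $t\colon V\to\Ab^1$ be a smooth morphism and $Z:=t^{-1}(0)$. For $n\geqslant1$, let
$p\colon V_n\to V$ be the cyclic cover given by $s^n=t$. The variety $V_n$ is smooth.
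Let $i\colon Z\to V_n$ be the embedding of the divisor $s=0$, and let
$j\colon V_n^\circ\to V_n$ be its complement. For $M\in\D(V)$, put
$$
M^{(n)}:=j_*j^*p^*M\,.
$$

\begin{lemma}\label{lemma-cyclic}
Let $M\in\D_c(V)$. For all sufficiently divisible $n$, multiplication by $s$ and the
restriction map form an exact triangle
$$
\rho(M^{(n)})\xrightarrow{\ s\ }\rho(M^{(n)})\to\rho(i_*i^*M^{(n)})\,.
$$
\end{lemma}
\begin{proof}
Let $e\colon\{0\}\to\P^1$. The map $L\OO(-1)\to\one$ given by the equation of the point
$0$ vanishes after applying $e^*$, because $e^*L\cong Le^*$. Its cone is $L\OO_0$, so the
map $\one\to e_*\one$ factors through a map $\kappa\colon L\OO_0\to e_*\one$. Fix
$\kappa$ and let $C$ be its cone.

Let $T$ be a smooth variety with a function $s\colon T\to\Ab^1\subset\P^1$, let $i$ be
the embedding of its zero locus, and let $G\in\D(T)$. Tensoring $G$ with $s^*\kappa$, we
factor the restriction map as
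$$
G\to G\otimes s^*L\OO_0\to i_*i^*G\,.
$$
By Lemma~\ref{lemma-rho}$(i)$, the functor $\rho$ takes the middle term to the cone of
multiplication by $s$ on $\rho(G)$. So it is enough to prove that
$\rho(M^{(n)}\otimes s^*C)=0$ for all sufficiently divisible $n$.

The objects $M$ with this property form a thick subcategory. Hence we may assume that
$M=f_*g^*LE$ is one of the generators from Lemma~\ref{lemma-gen}. If $f(T)\subset Z$,
then $M^{(n)}=0$. Otherwise we use the semistable reduction theorem \cite{KKMS}. For all
sufficiently divisible $n$, it gives a smooth variety $T_n$ and a proper morphism
$T_n\to T\times_VV_n$, which is an isomorphism over $V_n^\circ$, such that the divisor
$D$ of $s$ on $T_n$ is {\it reduced} and has simple normal crossings. Let
$h\colon T_n\to V_n$ and $g'\colon T_n\to Y$ be the induced morphisms, and let $i'$ and
$j'$ be the embeddings of $D$ and of its complement. By base change,
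$$
M^{(n)}\cong h_*(j'_*\one\otimes g'^*LE)\,.
$$
By the projection formula and Lemma~\ref{lemma-rho}$(i)$,$(ii)$, it remains to show that
$\rho(j'_*\one\otimes s^*C)=0$ on $T_n$.

We have
$$
\rho(j'_*\one)_q=\Omega^q(\log D)[-q]\,,\qquad
\rho(j'_!\one)_q=\Omega^q(\log D)(-D)[-q]\,,
$$
and the natural map from the second complex to the first is the inclusion. The first
formula is Proposition~\ref{prop-log}$(i)$. The second follows by induction on the number
of components of $D=D'+D_1$ from the localization triangle for $D_1$ and the exact
sequence \cite[2.3]{EV2}
$$
0\to\Omega^q(\log D)(-D)\to\Omega^q(\log D')(-D')\to
\Omega^q_{D_1}(\log D'|_{D_1})(-D'|_{D_1})\to 0\,.
$$
Since $D$ is the divisor of $s$, we get
$\rho(i'_*i'^*j'_*\one)_q=(\Omega^q(\log D)/s)[-q]$. Thus, in weight $q$ and up to a
shift, $\kappa$ induces an endomorphism of the sheaf $\Omega^q(\log D)/s$ that commutes
with the projection from $\Omega^q(\log D)$. This endomorphism is the identity, which
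finishes the proof.
\end{proof}

For a polar module $M$ on a smooth variety, we write $M\geqslant w$ if $\rho(M)_q=0$ for
all $q<w$.

\begin{prop}\label{prop-restr}
Let $M$ be a local system on a smooth variety $V$, and let $Z\subset V$ be a smooth
closed subvariety. If $M\geqslant w$, then $M|_Z\geqslant w$.
\end{prop}
\begin{proof}
The question is local on $V$. By induction on the codimension, we may assume that $V$ is
affine and $Z=t^{-1}(0)$ as above. Suppose that $\rho(M|_Z)\ne0$ and that its lowest
weight $u$, which exists by Lemma~\ref{lemma-Kunneth}, is less than $w$.

Since $M$ is dualizable, $M^{(n)}\cong p^*M\otimes j_*\one$. Also
$i^!\one\cong\one(-1)[-2]$ by property~(b). So for every $n$ there is an exact triangle
$$
i_*(M|_Z)(-1)[-2]\to p^*M\to M^{(n)}\,.
$$
After applying $\rho$, the first term vanishes in weight $u$. The same is true for the
image of this triangle under $i_*i^*$. Therefore
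\begin{equation}\label{eq-lowest}
\rho(M^{(n)})_u\cong\rho(p^*M)_u\,,\qquad
\rho(i_*i^*M^{(n)})_u\cong i_*\rho(M|_Z)_u\,.
\end{equation}
Put $A^m_n:=H^m(V_n,\rho(p^*M)_u)$ and $N^m:=H^m(Z,\rho(M|_Z)_u)$. For a sufficiently
divisible $n$, Lemma~\ref{lemma-cyclic} gives an exact sequence
$$
\ldots\to A^m_n\xrightarrow{\ s\ }A^m_n\xrightarrow{\ r\ }N^m\to A^{m+1}_n\to\ldots\,,
$$
where $r$ is the restriction to $Z$.

The group $\mu_n$ acts on $V_n$ over $V$, and hence on $A_n^m$. By~\eqref{eq-lowest}, we
have $A^m_n=H^m(M(V_n^\circ,V)_u)$. So Lemma~\ref{lemma-rho}$(iii)$ gives
$(A^m_n)^{\mu_n}=A^m_1$, and this is zero because $u<w$. The map $r$ is
$\mu_n$-invariant, since $\mu_n$ acts trivially on $Z$. Hence $r=0$, and multiplication
by $s$ is surjective on $A^m_n$.

Now decompose $A^m_n$ by the characters of $\mu_n$. Multiplication by $s$ maps each
component onto the next one in the cyclic order, and the component of the trivial
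character is zero. So all components are zero. Thus $A^m_n=0$ for all $m$, and hence
$N^m=0$ for all $m$. Since $Z$ is affine and $\rho(M|_Z)_u$ is in $D^b(Z)$, this complex
vanishes, which contradicts the choice of $u$.
\end{proof}

\subsection{Classification of local systems}

\begin{proof}[Proof of Theorem~\ref{theor-main}$(v)$]
Iterated extensions of the objects $LE(n)$ are constructible and dualizable. To prove
the converse, we first show that a local system $N$ on $Y$ is zero if $N\geqslant a$ and
$N^\vee\geqslant b$ with $a+b>0$. By Lemma~\ref{lemma-Kunneth}, we have
$N\boxtimes N^\vee\geqslant1$ on $Y\times Y$. Proposition~\ref{prop-restr} for the
diagonal gives $N\otimes N^\vee\geqslant1$. Then, by~\eqref{eq-adj},
$$
\Hom(N,N)=H^0(Y,\rho(N\otimes N^\vee)_0)=0\,,
$$
so that $N=0$.

Now let $M$ be any local system on $Y$. Choose $c\geqslant0$ such that $M\geqslant-c$
and $M^\vee\geqslant-c$. We construct local systems $N_w\geqslant w$ for $w\geqslant-c$,
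starting with $N_{-c}:=M$. Given $N_w$, put $E_w:=\rho(N_w)_w\in D^b(Y)$.
By~\eqref{eq-adj}, the identity of $E_w$ defines a morphism, which we complete to an
exact triangle
$$
LE_w(-w)\to N_w\to N_{w+1}\,.
$$
We have $LE_w(-w)\geqslant w$, and the first arrow induces an isomorphism on
$\rho(-)_w$. So $N_{w+1}\geqslant w+1$.

The dual of $LE_w(-w)$ is $LE_w^\vee(w)\geqslant-w$. The dual triangles for
$-c\leqslant w\leqslant c$ therefore show that $N_{c+1}^\vee\geqslant-c$. Since
$N_{c+1}\geqslant c+1$, we get $N_{c+1}=0$. Thus $M$ is an iterated extension of the
objects $LE_w(-w)$ with $-c\leqslant w\leqslant c$. This completes the proof of
Theorem~\ref{theor-main}.
\end{proof}

\section{Further properties of polar modules}\label{sect-further}

\subsection{The polar complex}

Let $X$ be a proper variety, $g\colon X\to Y$ a morphism to a smooth proper variety, and
$F$ a vector bundle on $Y$. We recall the polar complex $\Pol_\bullet(X,g^*F)$ from
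\cite{GR}. Its term of degree $p$ is the sum of the spaces $\Pol_Z$ over all irreducible
subvarieties $Z\subset X$ of dimension $p$. Here $\Pol_Z$ is the union of the spaces
$H^0(\bar U,\omega_{\bar U}(D)\otimes F)$ over all resolutions $\bar U\to Z$ and all
simple normal crossing divisors $D\subset\bar U$. The differential is the residue on the
normalization of $Z$ followed by the trace.

For a variety $U$ over $X$, define Borel--Moore homology in weight zero by
$$
H^{BM}_p(U,F):=\Hom(\one[p],K_U\otimes(LF)|_U)\,.
$$

\begin{prop}\label{prop-polar}
There is an isomorphism $H^{BM}_p(X,F)\cong H_p(\Pol_\bullet(X,g^*F))$.
\end{prop}
\begin{proof}
By Theorem~\ref{theor-main}$(i)$, the groups $H^{BM}$ are covariant for proper morphisms
and have localization sequences. As in \cite{BO}, the filtration by dimension of support
gives a spectral sequence
$$
E^1_{p,-m}=\bigoplus_{\dim Z=p}\ \varinjlim_{U\subset Z}H^{BM}_{p-m}(U,F)\
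\Longrightarrow\ H^{BM}_{p-m}(X,F)\,,
$$
where $U$ runs over the smooth affine dense open subsets of $Z$. Let $\bar U\to Z$ be a
projective model of $U$. By property~(b) and Lemma~\ref{lemma-rho}$(i)$,
$$
H^{BM}_{p-m}(U,F)\cong H^m(\bar U,\omega_{\bar U}(D)\otimes F)\,.
$$
For $m>0$, this group becomes zero when we add to $D$ a general hypersurface section of
large degree, by the theorems of Bertini and Serre. For $m=0$, the direct limit is
$\Pol_Z$. So the spectral sequence has a single row, with the terms of the polar complex.

By covariance for the normalization of $Z$, the differential is composed of maps of two
kinds. The first is induced by $j_*\one\to i_*\one(-1)[-1]$ for a smooth divisor in a
smooth variety, and the second by $\nu_*\one\to\one$ for a finite \'etale morphism $\nu$.
Logarithmic forms embed into rational forms, so we may identify these maps locally, after
applying $\rho$. Both maps are then linear over the algebra of regular forms. The first
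one kills regular forms and, by the choice of the orientation, takes $d\log t$ to $\pm1$,
where $t$ is a local equation of the divisor. So it is the residue, up to a sign
depending only on $p$. The second one commutes with \'etale base change and is the sum
for a trivial covering. So it is the trace.
\end{proof}

For $X=Y$ of dimension $d$, we have $K_Y=\one(d)[2d]$. Then
Proposition~\ref{prop-polar} and~\eqref{eq-main} give the isomorphism~\eqref{eq-GR} of
\cite{KRT,GR}.

\subsection{Higgs sheaves}

A {\it system of Hodge sheaves} on a smooth proper $Y$ is a graded coherent sheaf
$E=\bigoplus E^a$ with a linear map $\theta\colon E^a\to E^{a-1}\otimes\Omega^1_Y$ such
that $\theta\wedge\theta=0$ (cf.\ \cite{Si}). Its Dolbeault complex
$(E\otimes\Lambda_Y,\theta)$, with $E^a$ in weight $a$, is a graded $\Lambda_Y$-module.
It is an iterated extension of the modules $\Lambda_Y\otimes E^a(-a)$. Let
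${\rm Higgs}(Y)$ be the triangulated subcategory generated by all such Dolbeault
complexes in the derived category of graded $\Lambda_Y$-modules.

\begin{corol}
The functors $\widetilde L$ and $\rho$ are mutually inverse equivalences between
${\rm Higgs}(Y)$ and the category of local systems on $Y$.
\end{corol}
\begin{proof}
By Lemma~\ref{lemma-rho}$(i)$, the unit $A\to\rho\widetilde LA$ is an isomorphism for
$A=\Lambda_Y\otimes E(n)$. Hence $\widetilde L$ is fully faithful on ${\rm Higgs}(Y)$.
It is essentially surjective by Theorem~\ref{theor-main}$(v)$.
\end{proof}

The first half of this proof also applies to $U\subset B$ as in
Subsection~\ref{subsect-generic}. So the Dolbeault complexes of systems of Hodge sheaves
on $B$ with logarithmic poles embed fully faithfully into $\D_c(U)$, and all six
operations can be applied to them.

\subsection{Limits of the analogy}

A polar module on a non-proper variety remembers orders of growth at infinity. For
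example, let $\OO_\infty$ be the structure sheaf of the point $\infty\in\P^1$. The local
system $N=(L\OO_\infty)|_{\Ab^1}$ has zero restriction to every closed point of $\Ab^1$,
while $\Hom(\one,N)=k$ by Lemma~\ref{lemma-rho}$(i)$. So, unlike in topology, the stalks
at closed points do not detect zero objects. This is unavoidable in any theory with the
properties $(i)$ and $(iii)$ of Theorem~\ref{theor-main} in which $L$ commutes with
pull-backs. Indeed, the restriction of $L\OO_\infty$ to $\infty$ is $\one\oplus\one[1]$.
If $N$ were zero, localization would give $\Hom(\one,L\OO_\infty[-1])=k$, contrary
to~\eqref{eq-main}.

We do not construct a perverse $t$-structure on $\D_c(X)$ or a comparison functor from
mixed Hodge modules. The characteristic zero hypothesis is used for resolution of
singularities, for~\eqref{eq-EV}, for generic smoothness, for semistable reduction, and
for tame ramification and averaging over finite groups.

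\end{document}
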